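\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\newtheorem*{thmF}{Theorem F}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\rad}{Rad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Presentations of Solvable Groups]{Presentations of Finite Solvable Groups:\\
The Golod--Shafarevich Inequality and Deficiency Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

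\begin{abstract}
We extend the Golod--Shafarevich theorem from $p$-groups to solvable groups:
\begin{enumerate}
\item A finite solvable group that needs $d\ge1$ generators needs more than $d^2/4$ relations.
\item A finite solvable group with as many generators as relations can be generated by $3$ elements.
\item If a number field with $\rho$ infinite places has a finite Hilbert class field tower, then the Galois group of the whole tower has fewer than $2+2\sqrt{\rho+1}$ generators.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $d(G)$ for the least number of generators of a group $G$, and attach to a presentation with $n$ generators and $r$ relations the number
$$\chi=1-n+r.$$
If $G$ is finite then $\chi\ge1$, and $G$ has \emph{deficiency zero} if $\chi=1$ for some presentation. Our main results are the following three theorems. In Theorems A and C the presentation may be discrete or profinite.

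\begin{thmA}
Let $G$ be a finite group presented with $n$ generators and $r$ relations, and let $Q\ne1$ be a solvable quotient of $G$ with $d(Q)=d$. Then
$$r-n+d>d^2/4,\qquad\text{that is,}\qquad d<2+2\sqrt\chi .$$
In particular, if $G\ne1$ is solvable then $r>d(G)^2/4$.
\end{thmA}

\begin{thmB}
Every finite solvable group of deficiency zero can be generated by $3$ elements.
\end{thmB}

\begin{thmC}
Let $G$ be a finite group with a given presentation, and let $V$ be a nontrivial irreducible $\F_pG$-module on which $G$ induces a solvable group. Then $\dim H^1(G,V)\le\lceil2\sqrt\chi\,\rceil\dim V$.
\end{thmC}

In 1959 Mennicke \cite{men} found finite solvable groups of deficiency zero that need $3$ generators. It is an old question whether a finite group of deficiency zero can need $4$; see the surveys \cite{jr,hno}. The theorem of Golod and Shafarevich \cite{gs}, in the form due to Gasch\"utz and Vinberg \cite{vin}, is Theorem A for $p$-groups $Q$. It answers the question for nilpotent groups, but for other groups it bounds only $d(G/G')$. As far as we know, no absolute bound on $d(G)$ was available for solvable groups of deficiency zero. Theorem B settles the solvable case, and Mennicke's groups show that $3$ is best possible. The constant $1/4$ in Theorem A cannot be improved for profinite presentations, even for $p$-groups \cite{wis}.

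We follow the approach of Guralnick, Kantor, Kassabov and Lubotzky \cite{gkkl}, who count relations one irreducible module at a time and pass in both directions between presentations and cohomology. Their tool is Lubotzky's formula \cite{lub} for the least number $\hat r(G)$ of relations in a profinite presentation of a finite group:
\begin{equation}\label{lubotzky}
\hat r(G)=\max_{p,W}\Big(\Big\lceil\frac{\dim H^2(G,W)-\dim H^1(G,W)}{\dim W}\Big\rceil+d(G)-\xi_W\Big).
\end{equation}
Here $W$ runs over the irreducible $\F_pG$-modules, and $\xi_W$ is $0$ for the trivial module and $1$ otherwise. In \cite{gkkl} this yields upper bounds on the number of relations. We use the same point of view to obtain lower bounds. The formula says that the relations of type $W$ exceed the generators of type $W$ by at most $\chi\dim W$. Since few types can occur in low degree, few relations can have low degree.

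The argument also applies to infinite groups.

\begin{thmD}
Let $G$ be a group with a finite discrete presentation for which $\chi\ge1$. Assume that $G$ has no infinite torsion quotient, as is the case if $G$ is solvable. If $G_0$ has finite index $j$ in $G$, then every finite solvable quotient $Q$ of $G_0$ satisfies $d(Q)\le2+2\sqrt{j\chi}$.
\end{thmD}

Wilson \cite{wil} proved bounds of this kind for abelian $Q$. Using \eqref{lubotzky} to pass from cohomology back to presentations, we get the next result. In the classical theorem the same bound applies to the class group, which is the abelianization of $G$.

\begin{thmE}
Let $K$ be a number field with $\rho$ infinite places. If the Hilbert class field tower of $K$ is finite, with Galois group $G$ over $K$, then $d(G)<2+2\sqrt{\rho+1}$.
\end{thmE}

Finally we consider arbitrary finite groups. Let $\delta(G)\le d(G)$ be the least number of generators of the augmentation ideal of $\Z G$ as a module.

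\begin{thmF}
\begin{enumerate}
\item Every finite group $G\neq1$ satisfies $\delta(G)<4+2\sqrt{\hat r(G)}$. If $G$ has deficiency zero and $d(G)=\delta(G)$, then $d(G)\le10$.
\item For $G=\SL(2,5)^N$ we have $\hat r(G)=d(G)$, and $d(G)\to\infty$ with $N$.
\end{enumerate}
\end{thmF}

Part (2) is the computation of \cite[Lemma 3.14]{gkkl} with more factors, and we do not claim it as new. It shows that solvability cannot be dropped from Theorem A. We do not decide whether a \emph{nonsolvable} group with a \emph{discrete} presentation of deficiency zero can need $4$ generators.

The paper is arranged as follows. Sections \ref{strategy} and \ref{prelim} contain the plan of the proof and some known facts. Section \ref{algebras} gives a Golod--Shafarevich inequality with a finite group of operators, and Section \ref{saving} cancels most of its relations against generators. Theorems A--D are proved in Section \ref{solvable}, Theorem E in Section \ref{towers}, and Theorem F in Section \ref{nonsolvable}.

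\section{Strategy and Notation}\label{strategy}

\subsection{Strategy}
A solvable group needs many generators only if some irreducible module $V$ has large $H^1$. Let $m=\dim V$, let $k=\dim H^1(G,V)$, and let $H$ be the group induced on $V$. Applying the classical inequality to the kernel of $G\to H$ gives $km<2+2\sqrt{\chi|H|}$. This is too weak, since $|H|$ is not bounded in terms of $m$.

Instead we work in a tensor algebra on which $H$ acts, with $V^k$ in degree $1$. The translates of one relator span at most $\binom{m^2+j-1}{j}$ dimensions in degree $j$, whatever the order of $H$. We then adjoin generators of higher degree, which cancel all but about $\chi$ of the $r$ relators. This step is modelled on the method of saving relations in \cite[Lemma 3.15]{gkkl}. Shapiro's Lemma reduces us to primitive $V$, where the error in the cancellation is small.

Koch and Venkov \cite{kv} and Schoof \cite{sch} used an operator of order $2$ to push relations into higher degree. Our algebra is also reminiscent of Hain's relative completion \cite{hain}.

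\subsection{Notation}
We fix a presentation $G=\langle x_1,\dots,x_n\mid w_1,\dots,w_r\rangle$ with $\chi\ge1$, in one of two situations:
\begin{enumerate}
\item[(I)] $G$ is finite and the presentation is profinite;
\item[(II)] the presentation is discrete and $G$ has no infinite torsion quotient.
\end{enumerate}
A discrete presentation of a finite group is also a profinite one. Let $F$ be the free profinite group on the $x_i$ in case (I), and the free group in case (II).

Throughout, $H$ is a finite quotient of $G$, and $R$ is the kernel of $F\to H$. We let $\F$ be a finite field of characteristic $p$ that is a splitting field for all subgroups of $H$. Modules are left modules, and $h^i(G,M)=\dim H^i(G,M)$. The projective cover of an irreducible $\F H$-module $W$ is $P(W)$.

For an $\F H$-module $M$, let $\cf(M)$ be the space of functions $H\to\F$ spanned by the matrix coefficients of $M$. It is dual to $\F H/\mathrm{Ann}(M)$, so a cyclic submodule of $M$ has dimension at most $\dim\cf(M)$. Also $\cf(M\otimes M')=\cf(M)\cf(M')$.

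\section{Preliminaries on Generators and Modules}\label{prelim}

The first lemma is due to Gasch\"utz \cite{gas} and to Cossey, Gruenberg and Kov\'acs \cite{cgk}; see also \cite{gru}.

\begin{lemma}\label{generators}
For a finite group $Q\ne1$,
$$\delta(Q)=\max_{p,V}\big(\xi_V+\lceil h^1(Q,V)/\dim V\rceil\big),$$
where $V$ runs over the irreducible $\F_pQ$-modules. If $Q$ is solvable then $d(Q)=\delta(Q)$.
\end{lemma}

The ratio $h^i/\dim$ does not change when an irreducible $\F_p$-module is replaced by an irreducible constituent over $\F$ \cite[Lemma 3.2]{gkkl}. We may therefore work over $\F$.

\begin{lemma}\label{schreier}
A subgroup $G_0$ of finite index $j$ in $G$ has a presentation of the same type, \textup{(I)} or \textup{(II)}, with $j\chi$ in place of $\chi$.
\end{lemma}

\begin{proof}
Reidemeister--Schreier rewriting gives $1+j(n-1)$ generators and $jr$ relations. Suppose that $G_0/K$ is an infinite torsion group. Then $K$ has finitely many conjugates in $G$, and the quotient of $G$ by their intersection is an infinite torsion group.
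\end{proof}

\begin{lemma}\label{projective}
There are a projective $\F H$-module $Y$ and a cocycle $c:F\to Y$ with the following properties.
\begin{enumerate}
\item $c(R)$ spans $Y$.
\item $Y\oplus\F H\oplus\bigoplus_WP(W)^{h^1(H,W)}\cong(\F H)^n\oplus P(\F)$, where $W$ runs over the irreducible $\F H$-modules.
\item Let $V$ be an irreducible $\F H$-module with $H^1(H,V)=0$, and let $k=h^1(G,V)$. There is an epimorphism $\varphi:Y\to V^k$ with $\varphi(c(w_i))=0$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I_H$ be the augmentation ideal of $\F H$. Let $\partial:F\to(\F H)^n$ be the cocycle sending $x_i$ to the $i$th basis vector, and let $\pi:(\F H)^n\to I_H$ send that vector to $x_i-1$. Then $\partial(R)$ spans $\ker\pi$, which is the relation module \cite{gru}. Write $(\F H)^n=P_1\oplus Y$, where $\pi|_{P_1}$ is a projective cover and $Y\le\ker\pi$. Let $c$ be the $Y$-component of $\partial$. Then (1) holds.

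If $\F H=P(\F)\oplus P'$, then $I_H\cong\rad P(\F)\oplus P'$. The multiplicity of $W$ in the head of $\rad P(\F)$ is $h^1(H,W)$. This determines $P_1$ and gives (2).

Choose cocycles $G\to V$ representing a basis of $H^1(G,V)$, and write their lifts to $F$ as $\varphi_i\partial$ with $\varphi_i\in\Hom_H((\F H)^n,V)$. Since $V$ is irreducible, $\varphi_i$ agrees on $P_1$ with $\psi_i\pi$ for some $\psi_i\in\Hom_H(I_H,V)$. Now $\psi_i\pi\partial$ is a cocycle of $H$, hence a coboundary. Subtracting it, we may assume that $\varphi_i(P_1)=0$. The $\varphi_i$ are then linearly independent on $Y$. As $V$ is absolutely irreducible, $\varphi=(\varphi_1,\dots,\varphi_k)$ maps $Y$ onto $V^k$. Finally, $\varphi c$ is a cocycle of $G$, so it vanishes on the relators.
\end{proof}

\begin{lemma}\label{primitive}
Let $H\le\GL(V)$ be solvable, irreducible and primitive, with $m=\dim V\ge2$. Let $Z$ be the group of scalars in $H$ and let $A$ be the Fitting subgroup.
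\begin{enumerate}
\item $Z\ne1$, $p\nmid|A|$, and $|A:Z|=\ell^2$ for a divisor $\ell\ge2$ of $m$. The Brauer character of $V$ vanishes on $A\setminus Z$.
\item Put $\eta=1$ if $\ell=2$. Otherwise let $\eta$ be $3$ times the number of prime factors of $\ell$, counted with multiplicity. For irreducible $W$ we have $h^1(H,W)\le\eta\dim W$, and $h^1(H,W)=0$ unless $A$ is trivial on $W$.
\item $\eta\le3\ell^2/8$ and $\eta\le3\log_2m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $O_p(H)=1$, and every abelian normal subgroup of $H$ is scalar. By the structure theory of such groups \cite[\S\S1--2]{mw}, $A$ is a central product of $Z=Z(A)$ and extraspecial groups, and $H/A$ acts faithfully on $A/Z\cong\prod_q\F_q^{2a_q}$. The irreducible constituents of $V$ on $A$ have degree $\ell=\prod_qq^{a_q}$, and their characters vanish off $Z$. This gives (1).

As $A$ is a normal $p'$-subgroup, $H^1(H,W)\cong H^1(H/A,W^A)$. This embeds in $H^1(P,W^A)$ for a Sylow $p$-subgroup $P$ of $H/A$, so its dimension is at most $d(P)\dim W$. If $\ell=2$ then $P\le S_3$ is cyclic. In general $P$ has a normal series whose factors are $p$-subgroups of the groups $\GL(2a_q,q)$, with $q\neq p$. A finite completely reducible linear group of degree $2a$ can be generated by $3a$ elements \cite{kr}. Hence $d(P)\le3\sum a_q$, proving (2).

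For (3), check $\ell=2,3$ directly and use $3\log_2\ell\le3\ell^2/8$ for $\ell\ge4$.
\end{proof}

\section{Filtered Algebras}\label{algebras}

Let $T$ be the algebra of noncommutative power series over $\F$ in $y_1,\dots,y_l$, where $y_i$ has integer weight $d_i\ge1$. Let $T_{>a}$ be the ideal of series all of whose monomials have weight greater than $a$. The following weighted form of Vinberg's inequality is well known (see \cite{ers}). We include the short proof.

\begin{lemma}\label{vinberg}
Let $0<t<1$. Let $I$ be the closed ideal generated by countably many elements $s_j\in T_{>e_j-1}$, where $e_j\ge1$ and $\sum t^{e_j}<\infty$. If the numbers $\beta_a=\dim T/(I+T_{>a})$ are bounded, then $1-\sum t^{d_i}+\sum t^{e_j}>0$.
\end{lemma}

\begin{proof}
For $a\ge0$ we have $T_{>a}=\bigoplus_iT_{>a-d_i}\,y_i$ and
$$I+T_{>a}=\sum_iIy_i+\sum_jTs_j+T_{>a}.$$
Thus $T_{>0}/(I+T_{>a})$ is the quotient of $\bigoplus_iT/(I+T_{>a-d_i})$ by the images of the $Ts_j$. The image of $Ts_j$ is a quotient of $T/(I+T_{>a-e_j})$. Hence
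$$\beta_a-\sum_i\beta_{a-d_i}+\sum_j\beta_{a-e_j}\ge1,$$
where $\beta_a=0$ for $a<0$. Multiply by $t^a$ and sum over $a\ge0$.
\end{proof}

Now let $Y$ be a finite-dimensional $\F H$-module, with a chain of submodules $Y=Y_{>0}\ge Y_{>1}\ge\cdots$ that reaches $0$. Choose a basis adapted to the chain, and give weight $a$ to the basis vectors in $Y_{>a-1}\setminus Y_{>a}$. Let $T$ be the completed tensor algebra of $Y$. Then $H$ acts on $T$ and preserves each $T_{>a}$. Let $\gamma_a$ be the largest dimension of a cyclic submodule of $T_{>1}/T_{>a}$.

\begin{proposition}\label{main}
Suppose that $c:F\to Y$ is a cocycle such that $c(R)$ spans $Y$ and $c(w_i)\in Y_{>1}$ for all $i$. Put
$$\Phi(t)=1-(1-t)\sum_{a\ge1}\dim(Y/Y_{>a})\,t^a+r(1-t)\sum_{a\ge2}\gamma_at^a.$$
For $0<t<1$ we have $\Phi(t)>0$ in case \textup{(I)}, and $\Phi(t)\ge0$ in case \textup{(II)}.
\end{proposition}

\begin{proof}
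The group $(1+T_{>0})\rtimes H$ is profinite. Map $F$ to it by $x_i\mapsto(1+c(x_i))\bar x_i$, where bars denote images in $H$. Write the image of $g$ as $u(g)\bar g$. The component of $u$ of tensor degree one is a cocycle that agrees with $c$ on the $x_i$, so it equals $c$. Therefore $u(w_i)-1\in T_{>1}$.

Let $S$ be the $\F H$-module generated by the $r$ elements $u(w_i)-1$. Then $S\le T_{>1}$, and $\dim S/(S\cap T_{>a})\le r\gamma_a$. Take a basis $\{s_j\}$ of $S$ adapted to the subspaces $S\cap T_{>a}$, with weights $e_j$. Then
\begin{equation}\label{compare}
1-\sum t^{d_i}+\sum t^{e_j}\le\Phi(t).
\end{equation}
The closed ideal $I$ generated by $S$ is $H$-invariant, so we obtain a homomorphism $G\to(T/I)^\times\rtimes H$.

The restriction of $u$ to $R$ is a homomorphism, so the span of $u(R)$ is a subalgebra. Since $c(R)$ spans $Y$, this subalgebra maps onto $T/T_{>a}$ for every $a$. In case (I) the image of $R$ in $(T/I)^\times$ is finite, so the $\beta_a$ are bounded. Lemma \ref{vinberg} and \eqref{compare} give $\Phi(t)>0$.

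In case (II) we use Golod's device of adding torsion relations, as in \cite{wil}. Suppose that $\Phi(t)<0$. List the elements of $R$ as $g_1,g_2,\dots$, and choose powers $q_i$ of $p$ with $|H|\sum t^{q_i}<-\Phi(t)$. Enlarge $I$ by the $H$-translates of the elements $(u(g_i)-1)^{q_i}\in T_{>q_i-1}$. The image of $G$ in $(T/I)^\times\rtimes H$ is now a torsion group, hence finite. So the $\beta_a$ are again bounded, contrary to Lemma \ref{vinberg}.
\end{proof}

\section{Faithful Irreducible Modules and Saving Relations}\label{saving}

In this section $V$ is a faithful irreducible $\F H$-module of dimension $m$, and $k=h^1(G,V)$. We assume that the group $Z$ of scalars in $H$ has order $z\ge2$. It acts on $V$ by a character $\lambda$ of order $z$. As $p\nmid z$, we have $H^1(H,V)=0$.

Let $\cO_j=\cf(V^{\otimes j})$. This space is spanned by the monomials of degree $j$ in the $m^2$ matrix entries, so
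\begin{equation}\label{binomial}
\dim\cO_j\le\binom{m^2+j-1}{j}.
\end{equation}
Set
$$C_a=\cO_2+\dots+\cO_a\quad(2\le a\le z),\qquad C_a=\cO_1+\dots+\cO_a\quad(a>z).$$
Let $\fc_a$ be the ideal of $\F H$ orthogonal to $C_a$; it is the annihilator of the corresponding tensor powers of $V$. The algebra $\sum_{j\ge1}\cO_j$ separates the points of $H$ and has no common zero. It therefore contains every function on $H$, and $\fc_a=0$ for large $a$. For a module $M$, put $\nu_a(M)=\dim M/\fc_aM$. Note that $\nu_a(\F H)=\dim C_a$.

\begin{proposition}\label{saved}
For $a\ge2$ let
$$\epsilon_a=\chi\dim C_a-\nu_a(P(\F))+\sum_Wh^1(H,W)\,\nu_a(P(W)).$$
Then on $0<t<1$ the function
$$\Phi_0(t)=1-km(t-t^{z+1})+(1-t)\sum_{a\ge2}\epsilon_at^a$$
is positive in case \textup{(I)} and nonnegative in case \textup{(II)}.
\end{proposition}

\begin{proof}
Take $Y$, $c$ and $\varphi$ from Lemma \ref{projective}. Put $Y_{>1}=\ker\varphi$, and $Y_{>a}=\ker\varphi\cap\fc_aY$ for $a\ge2$. Proposition \ref{main} applies to this chain.

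If $a>z$ then $\fc_a$ annihilates $V$, so $Y_{>a}=\fc_aY$. If $2\le a\le z$ then $Z$ acts on $Y/\fc_aY$ with characters among $\lambda^2,\dots,\lambda^a$. None of these is $\lambda$, so $Y/Y_{>a}\cong V^k\oplus Y/\fc_aY$. It follows that
\begin{equation}\label{Yseries}
(1-t)\sum_{a\ge1}\dim(Y/Y_{>a})t^a=km(t-t^{z+1})+(1-t)\sum_{a\ge2}\nu_a(Y)t^a.
\end{equation}
It also follows that $\cf(Y/Y_{>a})\le\cO_1+\dots+\cO_a$ for all $a\ge1$, and that $Z$ acts on $Y_{>a-1}/Y_{>a}$ as $\lambda^a$ for $a\le z$.

We claim that $\gamma_a\le\dim C_a$. Consider the natural map
$$Y^{\otimes s}\longrightarrow\bigoplus_{\substack{a_1,\dots,a_s\ge1\\ a_1+\dots+a_s\le a}}(Y/Y_{>a_1})\otimes\dots\otimes(Y/Y_{>a_s}).$$
Inspecting basis tensors shows that its kernel is $Y^{\otimes s}\cap T_{>a}$. Since $\cO_i\cO_j=\cO_{i+j}$, we get
$$\cf(T_{>0}/T_{>a})\le\cO_1+\dots+\cO_a.$$
This proves the claim for $a>z$. If $a\le z$, then $Z$ acts on $T_{>1}/T_{>a}$ with characters among $\lambda^2,\dots,\lambda^a$. Under translation $Z$ acts on $\cO_j$ as $\lambda^j$, so the summand $\cO_1$ can be omitted. This proves the claim in the remaining case.

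By Lemma \ref{projective}(2), $r\dim C_a-\nu_a(Y)=\epsilon_a$. Together with the claim and \eqref{Yseries}, this gives $\Phi\le\Phi_0$.
\end{proof}

\section{Solvable Groups}\label{solvable}

Put $D=\lceil2\sqrt\chi\,\rceil$ in case (I), and $D=\lfloor2\sqrt\chi\rfloor+1$ in case (II). Thus $D\ge2$ and
\begin{equation}\label{Dbounds}
2\sqrt\chi\le D\le1+2\sqrt\chi,
\end{equation}
and the second inequality is strict in case (I). Let $V$ be a faithful irreducible $\F H$-module with $H$ solvable. As before, $m=\dim V$ and $k=h^1(G,V)$.

\subsection{Dimension one}

\begin{lemma}\label{linear}
Suppose that $m=1$. Then $k\le D+1$ if $V$ is trivial, and $k\le D$ otherwise.
\end{lemma}

\begin{proof}
We may assume that $k\geq1$. We treat case (I); in case (II) the strict inequalities become weak ones.

For trivial $V$ this is the classical theorem. Here $H=1$ and $Y=\F^n$. Take $Y_{>1}=\ker\varphi$ and $Y_{>2}=0$. Proposition \ref{main} gives $1-kt+(\chi-1+k)t^2>0$ on $(0,1)$. The minimum of this quadratic lies in $(0,1)$, so its discriminant is negative. Thus $(k-2)^2<4\chi$.

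If $V$ is nontrivial, then $H=Z$ is cyclic of order $z\geq2$ prime to $p$. Here $\dim C_a=\min\{a-1,z\}$, and $C_a$ contains the constants exactly when $a\ge z$. Hence
\begin{align*}
\Phi_0(t)&=1-k(t-t^{z+1})+\chi(t^2+\dots+t^{z+1})-t^z\\
&=\frac{1-t^z}{1-t}\,\big(1-(k+1)t+(k+\chi)t^2\big).
\end{align*}
The last factor has its minimum in $(0,1)$, so $(k+1)^2<4(k+\chi)$. Thus $(k-1)^2<4\chi$.
\end{proof}

\subsection{Primitive modules}

\begin{lemma}\label{primitive case}
If $V$ is primitive and $m\ge2$, then $k\le Dm$.
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{primitive}. Put $\mu=m^2$ and
$$f(t)=(1-t)^{-\mu}-1-\mu t,\qquad\varepsilon(t)=\exp\Big(\mu\sum_{j\ge2}\frac{t^j}{j}\Big)-1=e^{-\mu t}(1-t)^{-\mu}-1.$$
Both have nonnegative Taylor coefficients. By \eqref{binomial},
$$(1-t)\sum_{a\ge2}(\dim C_a)t^a\le f(t)+\mu t^3.$$

Since $A$ is a normal $p'$-subgroup, $\F[H/A]$ is the direct sum of the modules $P(W)^{\dim W}$ with $A$ trivial on $W$. So Lemma \ref{primitive}(2) gives
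$$\sum_Wh^1(H,W)\nu_a(P(W))\le\eta\,\nu_a(\F[H/A])=\eta\dim C_a^A.$$
As an $A$-module, $\cO_j$ is a quotient of the symmetric power $S^j(V^m)$. Molien's formula, with eigenvalues lifted to $\mathbb C$, now gives
$$(1-t)\sum_{a\ge2}(\dim C_a^A)t^a\le\frac1{|A|}\sum_{x\in A}\det(1-tx)^{-m}-1.$$
The average of $\det(1-tx)^{-m}$ over $Z$ is at most $1+f(t)$, because $z\ge2$. An element $x\in A\setminus Z$ has trace $0$, so
$$|\det(1-tx)^{-m}|=\Big|\exp\Big(m\sum_{j\ge2}\mathrm{tr}(x^j)\frac{t^j}{j}\Big)\Big|\le1+\varepsilon(t).$$
Put $g=\ell^{-2}f+(1-\ell^{-2})\varepsilon$. We have shown that
\begin{equation}\label{estimate}
\Phi_0(t)\le1-km(t-t^3)+\chi\big(f(t)+\mu t^3\big)+\eta\,g(t).
\end{equation}

Suppose that $k\ge Dm+1$. Put $v=1/D\le1/2$ and $t=1.6\,v/\mu$. Since $\chi\le D^2/4$, the right side of \eqref{estimate} is at most
$$\Psi(v)=1-\Big(\frac\mu v+m\Big)(t-t^3)+\frac{f(t)+\mu t^3}{4v^2}+\eta\,g(t).$$
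Regard $\Psi$ as a power series in $v$. Its coefficients of degree at least $2$ are nonnegative, so it is convex on $[0,1/2]$. We show that it is negative at both ends, which contradicts Proposition \ref{saved}.

First, $\Psi(0)=-0.6+0.32(1+1/\mu)<0$. At $v=1/2$ we have $t=0.8/\mu$ and
$$\Psi(1/2)=1-(1.6+0.8/m)(1-t^2)+f+\mu t^3+\eta g.$$
For $m\le4$ the following are upper bounds. When $m=4$ we have used $\ell=4$, since $\ell=2$ gives a smaller value of $\eta g$.
$$
\begin{array}{c|cccc}
m&f&\varepsilon&\eta g&\Psi(1/2)\\ \hline
2&0.6415&0.0970&(f+3\varepsilon)/4&-0.01\\
3&0.5114&0.0386&(f+8\varepsilon)/3&-0.06\\
4&0.4721&0.0210&3(f+15\varepsilon)/8&-0.02
\end{array}
$$

Let $m\ge5$. Then $\ln(1+\varepsilon)\le\mu t^2/(2(1-t))$, whence $\varepsilon\le0.34/\mu$. It follows that
$$f=e^{0.8}(1+\varepsilon)-1.8\le0.4256+0.76/\mu.$$
Also $(1.6+0.8/m)t^2+\mu t^3\le0.07/\mu$. By Lemma \ref{primitive}(3), $\eta g\le3f/8+3\varepsilon\log_2m$. Adding these estimates gives
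$$\Psi(1/2)\le-0.014-\frac{0.8}m+\frac{1.12+1.02\log_2m}{m^2}.$$
This is negative, because $1.12+1.02\log_2m<0.8m$ for $m\ge5$.
\end{proof}

\subsection{The general case}

\begin{proposition}\label{general}
If $V$ is nontrivial, then $k\le Dm$.
\end{proposition}

\begin{proof}
By the last two lemmas we may assume that $V$ is imprimitive. Then $V$ is induced from a primitive irreducible module $V_0$ for a subgroup $G_0$ of index $j\ge2$. The group induced on $V_0$ is solvable. It is nontrivial, since a permutation module of degree $j\geq2$ is reducible. By Shapiro's Lemma, $h^1(G_0,V_0)=k$.

Apply the last two lemmas to $G_0$, using Lemma \ref{schreier} and \eqref{Dbounds}. We get $k\le(1+2\sqrt{j\chi})\,m/j$. Since $j\ge2$ and $\chi\ge1$,
$$k/m\le(1/2+\sqrt2)\sqrt\chi<2\sqrt\chi\le D.\qedhere$$
\end{proof}

\begin{proof}[Proofs of Theorems A--D]
Theorem C is case (I) of Proposition \ref{general}.

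Let $Q\ne1$ be a finite solvable quotient of $G$. For every $Q$-module $V$, inflation embeds $H^1(Q,V)$ in $H^1(G,V)$. So Lemmas \ref{generators} and \ref{linear} and Proposition \ref{general} give $d(Q)\le D+1$.

In case (I) this says that $d=d(Q)<2+2\sqrt\chi$. As $d\ge1$ and $\chi\geq1$, this is equivalent to $(d-2)^2<4\chi$, that is, to $r-n+d>d^2/4$. Since $n\ge d$, Theorem A follows. Theorem B is the case $\chi=1$. Theorem D follows from case (II) applied to $G_0$, by Lemma \ref{schreier}.
\end{proof}

\section{Class Field Towers}\label{towers}

Let $L$ be the top field of the tower in Theorem E. Then $L$ has class number $1$, the extension $L/K$ is Galois and unramified at all places, and its group $G$ is solvable. We may assume that $G\ne1$. Theorem E follows from Theorem A and the next lemma. The lemma is the analog of Shafarevich's bound for $p$-class towers; related bounds for general Galois groups were proved by Liu \cite{liu}.

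\begin{lemma}
The group $G$ has a profinite presentation with $\chi\le\rho+1$.
\end{lemma}

\begin{proof}
The infinite places of $L$ form $\rho$ regular orbits of $G$. Since $L/K$ is unramified and $L$ has class number $1$, Tate's sequence \cite{tate} for these places gives an exact sequence
$$0\to U\to X\to(\Z G)^b\to(\Z G)^\rho\to\Z\to0.$$
Here $U$ is the unit group of $L$, and $X$ is finitely generated and cohomologically trivial. By Dirichlet's unit theorem, $\Q\otimes X\cong(\Q G)^b$. The torsion subgroup of $X$ is that of $U$, so it is cyclic.

Fix a prime $p$. The module $\Z_p\otimes X$ has projective dimension at most $1$ over $\Z_pG$ \cite[VI.8]{brown}. Let $0\to X_1\to X_0\to\Z_p\otimes X\to0$ be a minimal projective resolution. The map $X_1/pX_1\to X_0/pX_0$ has kernel of order at most $p$, and its image lies in the radical.

This map kills every irreducible submodule. Otherwise the injective hull of such a submodule would embed in $\rad(X_0/pX_0)$ and split off from $X_0/pX_0$, which is impossible. So $X_1$ is zero or indecomposable, and hence is a summand of $\Z_pG$. Projective $\Z_pG$-modules are determined by their characters, so $X_0\cong X_1\oplus(\Z_pG)^b$. Thus $\Z_p\otimes X$ is generated by $b+1$ elements.

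Let $W$ be an irreducible $\F_pG$-module. Since $X/U$ is the kernel of the map $(\Z G)^b\to(\Z G)^\rho$, we have
\begin{align*}
h^2(G,W)-h^1(G,W)+h^0(G,W)&=\dim\Hom_G(X/U,W)+(\rho-b)\dim W\\
&\le(\rho+1)\dim W.
\end{align*}
By \eqref{lubotzky}, $\hat r(G)\le d(G)+\rho$. A presentation with $\hat r(G)$ relations has at least $d(G)$ generators, so it has $\chi\le\rho+1$.
\end{proof}

\section{Nonsolvable Groups}\label{nonsolvable}

\begin{proof}[Proof of Theorem F]
(1) Take a profinite presentation with $r=\hat r(G)$ relations. Let $V$ be an irreducible $\F G$-module of dimension $m$. Let $N$ be its kernel and $H=G/N$, and put $k=h^1(G,V)-h^1(H,V)$ and $\kappa=k/m$.

By the inflation--restriction sequence, there are $k$ cocycles $G\to V$ whose restrictions to $N$ are linearly independent. They form a cocycle $c:G\to Y=V^k$. The span of $c(N)$ is a submodule, and it is all of $Y$ because $V$ is absolutely irreducible.

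Apply Proposition \ref{main} with $Y_{>1}=0$. Here $\gamma_a\le m^4+m^6+\dots+m^{2a}$. Putting $t=x/m^2$, we obtain
$$1-\kappa x+\frac{rx^2}{1-x}>0\qquad(0<x<1).$$
As in Lemma \ref{linear}, this forces $\kappa<1+2\sqrt r$. By a theorem of Aschbacher and Guralnick \cite{ag}, $h^1(H,V)<m$. Therefore
$$\xi_V+\lceil h^1(G,V)/m\rceil<\kappa+3<4+2\sqrt r,$$
and Lemma \ref{generators} gives the first assertion. If $G$ has deficiency zero, then $\hat r(G)=d(G)$ by \cite[Lemma 3.15]{gkkl}. The inequality $d<4+2\sqrt d$ forces $d\le10$.

(2) The group $S=\SL(2,5)$ is perfect and has a presentation with $2$ generators and $2$ relations. Hence $h^1(S,\F)=h^2(S,\F)=0$. For nontrivial irreducible $W$, both $h^1(S,W)$ and $h^2(S,W)-h^1(S,W)$ are at most $\dim W$.

An irreducible $\F G$-module $M$ is a tensor product of $N$ irreducible $\F S$-modules, and we apply the K\"unneth formula. If exactly one factor is nontrivial, then $h^1(G,M)$ and $h^2(G,M)$ are those of that factor. If exactly two are nontrivial, then $h^1(G,M)=0$ and $h^2(G,M)\le\dim M$. In all other cases both vanish. So \eqref{lubotzky} gives $\hat r(G)\le d(G)$, and equality holds because $G$ is finite. Counting homomorphisms onto $A_5$ shows that $N\le60^{d(G)}$.
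\end{proof}

Thus for profinite presentations the four-generator problem has a complete answer: deficiency zero allows $3$ generators for solvable groups, and arbitrarily many in general. The following question remains.

\begin{question}
Is there a finite nonsolvable group that needs $4$ generators and has a discrete presentation of deficiency zero?
\end{question}

By Theorem A, every solvable quotient of such a group can be generated by $3$ elements. If there is no such group, then for large $N$ the group $\SL(2,5)^N$ needs more discrete relations than profinite ones. Whether that can happen for a finite group is asked in \cite[\S13]{gkkl}.

\end{document}
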